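\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\allowdisplaybreaks
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\bL{{\mathbb L}}
\def\bM{{\mathbb M}}
\def\cJ{{\mathcal J}}
\def\cR{{\mathcal R}}
\def\cG{{\mathcal G}}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\fa{{\mathfrak a}}
\def\eps{\epsilon}
\def\ED{E_{\rm D}}
\def\HM{H_{\rm MG}}
\def\Vi{V_{\rm int}}
\def\dbar{\overline\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Trb}{\underline{\Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{[\![#1]\!]}

\title{From the three-dimensional Schr\"odinger operator to the Bistritzer--MacDonald model: spectrum, density of states and magic angles of twisted bilayer graphene}
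\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Bistritzer--MacDonald model from the Schr\"odinger operator on $L^2(\R^3)$ generated by two twisted honeycomb layers, with no tight-binding approximation and no hypothesis on the form of the interlayer coupling. The twist angle tends to zero, through commensurate or incommensurate values, and the interlayer distance grows at least logarithmically, so that the Bistritzer--MacDonald coupling constant stays bounded. We prove a norm resolvent approximation with a power rate. It gives two-sided control of the spectrum near the Dirac energy, the dynamics of all low-energy states, the density of states on the moir\'e energy scale, and the exact number of states between two gaps. The tunnelling amplitude is computed from the monolayer Bloch functions. The layers may be strained, relaxed and corrugated. For suitable moir\'e-periodic deformations, we then prove that the Schr\"odinger operator itself has a magic angle: an isolated band forms at the Dirac energy, with exactly four states per moir\'e cell and an arbitrarily small ratio of width to gap.
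\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In a sheet of graphene, two Bloch bands touch conically at the corners $\pm K$ of the Brillouin zone, at an energy $\ED$ called the Dirac energy. For continuum Schr\"odinger operators with honeycomb symmetry, this was proved in \cite{FW,FLW}. Twisted bilayer graphene (TBG) consists of two such sheets, a distance $d$ apart, whose orientations differ by a small angle $\theta$. Building on \cite{LPC}, Bistritzer and MacDonald \cite{BM} modelled its electrons near the energy $\ED$ by two Dirac operators coupled through a moir\'e-periodic matrix potential. They predicted that nearly flat bands appear at special ``magic'' angles. Superconductivity was later observed near the first of these angles \cite{Cao}.

The Bistritzer--MacDonald (BM) model is now a mathematical subject in its own right. Its chiral limit has exactly flat bands \cite{TKV,BEWZ,WL,BHZ}; see \cite{Zw} for a survey and \cite{BQTWY,HS} for results away from that limit. These works take the moir\'e-scale Hamiltonian as given. The Schr\"odinger operator that it is meant to approximate acts in three dimensions, has infinitely many atomic-scale bands, and is not periodic for most $\theta$. Does it have the spectrum that the BM model predicts? Can it have magic angles?

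\medskip

The existing rigorous derivations start from tight-binding models, in which the interlayer hopping function is part of the data. Watson, Kong, MacDonald and Luskin \cite{WKML} showed that wave packets follow the BM dynamics when this function has suitable decay and scaling. Their result was extended to higher orders in \cite{QKLW,BCMQ}, and to strained and in-plane relaxed layers in \cite{KLW}. Densities of states of tight-binding and continuum models are compared in \cite{QWM}.

Less is known for Schr\"odinger operators. Canc\`es, Garrigue and Gontier \cite{CGG} formally obtained a BM-like model by restricting an approximate Kohn--Sham Hamiltonian to slowly modulated monolayer Bloch functions. Malinovitch \cite{Mal} studied Dirac points of a two-dimensional model at commensurate angles, and Meng \cite{Meng} constructed localized quasimodes for general two-scale operators. Canc\`es and Meng \cite{CM} expanded in powers of $\eps=\sin(\theta/2)$ the densities of states of both the atomic-scale and the moir\'e-scale Hamiltonians, for fixed $d$ and fixed test functions. Such test functions do not resolve energy differences of order $\eps$, which is the scale of the moir\'e bands. The relation between the two densities of states near the Fermi level is left open in \cite{CM}.

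\medskip

In this article, we establish that relation, and the stronger statement that the two operators themselves are close. For rigid layers, the operator is
\[
H=-\Delta+\sum_{s=\pm}V\big(\cR_{s\theta/2}x,\;z-sd/2\big)\quad\text{on }L^2(\R^2_x\times\R_z),
\]
where $V$ is the monolayer potential and $\cR_\vartheta$ is the rotation by $\vartheta$. Let $\kappa=(|K|^2-\ED)^{1/2}$. We prove that, when $e^{-\kappa d}=O(\eps)$, the operator $\eps^{-1}(H-\ED)$ is approximated in the norm resolvent sense by two copies of the BM Hamiltonian, one for each valley. The tunnelling amplitudes are
\[
w_{\rm AA}=w_{\rm AB}=\pm2\kappa\,\fa^2e^{-\kappa d},
\]
where $\fa$ is the amplitude of the vacuum tail of a monolayer Bloch function. The theorem also covers deformed layers (Theorem~\ref{th:res}). We deduce the approximation of spectra, dynamics and densities of states (Theorem~\ref{th:cons}). Finally, we construct deformations for which the Schr\"odinger operator has an isolated, almost flat band at a magic angle (Theorem~\ref{th:magic}). To our knowledge, these are the first rigorous derivation of the BM model from a Schr\"odinger operator and the first proof that such an operator can have a magic angle.

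We use the trial functions of \cite{CGG}. The main difficulty is to show that they account for \emph{all} states of energy $\ED+O(\eps)$. A partition of unity between the layers produces errors that are powers of $1/d$, far larger than $\eps$. We instead split a state into one component per layer, in the manner of Faddeev \cite{Fad}, and close an exponentially weighted estimate on these components. The coupling is then computed from the vacuum tails, as in Bardeen's theory of tunnelling \cite{Bar}. Only three plane waves survive in a tail. Each integral that we have to average therefore involves a single lattice, and no small divisors appear.

The way we compare operators on different spaces follows Post \cite{Post}. For a single two-dimensional honeycomb medium with a line defect, resolvent approximations by Dirac operators were obtained in \cite{Dr,DW,AW}. The strain terms in our effective model are those of \cite{GRW} for one layer, and its general form agrees with \cite{Bal,KLW}.

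\medskip

Section~\ref{sec:models} introduces the models and Section~\ref{sec:main} states the results. Section~\ref{sec:mono} concerns the monolayer. The two main estimates for the bilayer are proved in Section~\ref{sec:two}. Sections~\ref{sec:proof} and \ref{sec:magic} contain the proofs of the theorems, and Section~\ref{sec:ex} verifies the assumptions for a class of atomic potentials.

\section{Mathematical models}\label{sec:models}

\subsection{Monolayer graphene}

We use units in which the kinetic energy is $-\Delta$. We write $D=(D_1,D_2)=-i\nabla$ for in-plane derivatives and $x^\perp=(-x_2,x_1)$. Inner products are antilinear in the first argument. Let
\[
\bL=\Z\, a_0\big(\tfrac12,-\tfrac{\sqrt3}2\big)+\Z\, a_0\big(\tfrac12,\tfrac{\sqrt3}2\big),\qquad
\tau=\Big(0,\frac{a_0}{\sqrt3}\Big),\qquad K=\Big(\frac{4\pi}{3a_0},0\Big).
\]
The atoms sit at $\pm\tau+\bL$. We denote by $\Omega$ a unit cell and by $\bL^*$ the set of $p$ with $p\cdot\bL\subset2\pi\Z$. Set $\omega=e^{2\pi i/3}$, $\cR=\cR_{2\pi/3}$ and $K_j=\cR^jK$ for $j=0,1,2$. The three vectors $K_j$ belong to $K+\bL^*$, and all other elements of this set have length at least $2|K|$. Moreover,
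\begin{equation}\label{eq:arith}
3K\in\bL^*,\qquad 2K\notin\bL^*,\qquad e^{iK_j\cdot\tau}=\omega^j .
\end{equation}

The monolayer Hamiltonian is $\HM=-\Delta+V$ on $L^2(\R^3)$. Its Bloch fibre $\HM(k)$ is the same differential operator acting on the space $L^2_k$ of functions with $f(x+R,z)=e^{ik\cdot R}f(x,z)$ for $R\in\bL$. The inner product of $L^2_k$ is $\langle f,g\rangle=\fint_\Omega\int_\R\overline fg\,dz\,dx$.

\begin{assumption}[Monolayer]\label{as:V}\leavevmode
\begin{enumerate}
\item (Symmetry) $V\in C^1(\R^3;\R)$ is $\bL$-periodic in $x$ and invariant under $x\mapsto\cR x$ and under each of the reflections $x_1\mapsto-x_1$, $x_2\mapsto-x_2$, $z\mapsto-z$.
\item (Dirac point) There is $\ED<0$ such that $\ker(\HM(K)-\ED)$ has dimension two, and $f\mapsto f(\cR\,\cdot,\cdot)$ acts on it with eigenvalues $\overline\omega$ and $\omega$.
\item (Semimetal) There is $c>0$ such that, for all $k\in\R^2$,
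\begin{equation}\label{eq:semi}
\dist\big(\ED,\sigma(\HM(k))\big)\ge c\,\dist\big(k,\{K,-K\}+\bL^*\big).
\end{equation}
\item (Decay) $|V|+|\nabla V|\le Ce^{-\beta|z|}$ for some $\beta>\kappa:=(|K|^2-\ED)^{1/2}$.
\end{enumerate}
\end{assumption}

Condition \eqref{eq:semi} says that the Fermi surface at $\ED$ consists of two conical points. Examples are given in Proposition~\ref{pr:ex}. We fix once and for all $\kappa_1$ and $\gamma$ with
\begin{equation}\label{eq:gamma}
\kappa<\kappa_1<\min\big\{\beta,\,(4|K|^2-\ED)^{1/2}\big\},\qquad
\gamma=\min\Big\{\frac12,\,\frac{\kappa_1}\kappa-1\Big\}.
\end{equation}
Note that $\kappa_1<2\kappa$.

Let $\Phi_1\in\ker(\HM(K)-\ED)$ be normalized, with $\Phi_1(\cR x,z)=\overline\omega\,\Phi_1(x,z)$. The antiunitary involution $\Theta f(x,z)=\overline{f(-x_1,x_2,z)}$ of $L^2_K$ preserves the line $\C\Phi_1$. We choose the phase so that $\Theta\Phi_1=\Phi_1$, and set $\Phi_2(x,z)=\Phi_1(x_1,-x_2,z)$. Then $\Phi_2$ has rotation eigenvalue $\omega$, and $\Theta\Phi_2=\Phi_2$. The indices $1,2$ play the role of the sublattices A and B. Both functions have the same parity $\varsigma\in\{\pm1\}$ in $z$; for the $\pi$ bands of graphene, $\varsigma=-1$. Define
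\begin{gather}
v=2\langle\Phi_1,D_1\Phi_2\rangle,\qquad g_0=-2\langle\Phi_1,D_1^2\Phi_1\rangle,\qquad g_1=-2\langle\Phi_1,D_1^2\Phi_2\rangle,\notag\\
\fa=-\frac1{2\kappa}\fint_\Omega\int_\R e^{-iK\cdot x+\kappa z}\,V\Phi_1\,dz\,dx.\label{eq:a}
\end{gather}
These four numbers are real, because $\Theta$ commutes with $D_1$ and $V$ and fixes $e^{iK\cdot x}$. The Bloch functions of the two valleys are $\Phi_m^+=\Phi_m$ and $\Phi_m^-=\overline{\Phi_m}$.

\subsection{Atomic-scale model for twisted bilayer graphene}

Let $\eps=\sin(\theta/2)>0$, and let $X=\eps x$ be the moir\'e variable. The layer $s\in\{+,-\}$ has an in-plane displacement $u_s(X)\in\R^2$ and a vertical displacement $h_s(X)\in\R$. Its own coordinates are $\Psi_s(x,z)=(y_s,t_s)$, where
\[
y_s=\cR_{s\theta/2}x-u_s(\eps x),\qquad t_s=z-\frac{sd}2-h_s(\eps x).
\]
The bilayer Hamiltonian, with domain $H^2(\R^3)$, and its rescaled version are
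\begin{equation}\label{eq:H}
H=-\Delta+V_++V_-+\Vi(z),\qquad V_s=V\circ\Psi_s,\qquad A=\frac{H-\ED}\eps .
\end{equation}
The real potential $\Vi$ accounts for an interlayer correction or a gate, and may be zero. For rigid layers ($u_s=0$, $h_s=0$), $H$ has the form of the operator $H_{d,\theta}$ of \cite{CGG,CM}, up to the choice of units.

\begin{assumption}[Geometry and regime]\label{as:G}
The fields $u_\pm$ and $h_\pm$ are smooth and fixed, and $\nabla u_\pm$ and $h_\pm$ are bounded together with all their derivatives. For a fixed $M>0$, the parameters $\theta$, $d$ and $\Vi\in C^1(\R)\cap L^2(\R)$ satisfy
\begin{equation}\label{eq:regime}
e^{-\kappa d}\le M\eps,\qquad \|\Vi\|_\infty+\|\Vi'\|_\infty\le M\eps .
\end{equation}
\end{assumption}

The deformations need not be periodic, and $u_\pm$ need not be bounded. Heterostrain and variations of the local twist angle are therefore included. Since $\cR_{s\theta/2}x=\cos(\theta/2)x+s\eps x^\perp$, the local stacking and the local distance are exact functions of $X$:
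\begin{equation}\label{eq:b}
y_+-y_-=b(X):=2X^\perp-u_+(X)+u_-(X),\qquad t_--t_+=d+h(X),
\end{equation}
where $h=h_+-h_-$.

\subsection{Effective moir\'e-scale model}

Let $\sigma=(\sigma_1,\sigma_2)$ be the Pauli matrices. The tunnelling matrix, the tunnelling amplitude and the coupling constant are
\begin{equation}\label{eq:T}
T(b)=\sum_{j=0}^2e^{-iK_j\cdot b}\begin{pmatrix}1&\overline\omega^j\\ \omega^j&1\end{pmatrix},\qquad
w=-2\varsigma\kappa\,\fa^2e^{-\kappa d},\qquad \lambda=\frac w\eps .
\end{equation}
For a real symmetric $2\times2$ matrix $e$, put
\[
S(e)=g_0(e_{11}+e_{22})+g_1\big((e_{11}-e_{22})\sigma_1-2e_{12}\sigma_2\big).
\]
With the strain $e^s=\frac12(\nabla u_s+\nabla u_s^T)$, the potential in the layer $s$ is
\[
S_s(X)=S(e^s(X))+\eps^{-1}\big\langle\Phi_1,\Vi(\,\cdot+sd/2+h_s(X))\Phi_1\big\rangle .
\]
The effective Hamiltonian of the valley $K$ is
\begin{equation}\label{eq:B}
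B^+=\begin{pmatrix}v\,\sigma\cdot D+S_+&\lambda e^{-\kappa h}\,T(b)\\ \lambda e^{-\kappa h}\,T(b)^*&v\,\sigma\cdot D+S_-\end{pmatrix}\quad\text{on }L^2(\R^2_X;\C^4).
\end{equation}
For the other valley we set $B^-c=\overline{B^+\overline c}$, and we let $B=B^+\oplus B^-$. We will see that $v\ne0$, so that $B$ is self-adjoint with domain $H^1(\R^2;\C^8)$.

For rigid layers and $\Vi=0$, the operator $\eps B^+$, written in the variable $x$, is the BM Hamiltonian with $w_{\rm AA}=w_{\rm AB}=w$, in the usual form where the $O(\theta)$ rotation of the Pauli matrices is omitted. Its dimensionless parameter is $\alpha=\lambda/(2v|K|)$. If $\fa\ne0$, the first condition in \eqref{eq:regime} says exactly that $\alpha$ stays bounded.

The two scales are related by the operator $\cJ:L^2(\R^2;\C^8)\to L^2(\R^3)$,
\begin{equation}\label{eq:J}
\cJ c=\cJ_+c_++\cJ_-c_-,\qquad
(\cJ_sc_s)(x,z)=\eps\sum_{\nu=\pm}\sum_{m=1}^2c^\nu_{s,m}(\eps x)\,\Phi^\nu_m\big(\Psi_s(x,z)\big).
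\end{equation}
Here $s$ labels the layer, $\nu$ the valley and $m$ the sublattice.

\section{Main results}\label{sec:main}

Unless stated otherwise, constants depend only on $V$, $\kappa_1$, $u_\pm$, $h_\pm$ and $M$. In particular, they do not depend on $\theta$, $d$ or $\Vi$. We write $\langle\zeta\rangle=1+|\zeta|$.

\begin{theorem}[Norm resolvent approximation]\label{th:res}
Under Assumptions~\ref{as:V} and \ref{as:G}, there are $C,\eps_0>0$ such that, for $\eps\le\eps_0$ and $\zeta\in\C\setminus\R$,
\begin{equation}\label{eq:res}
\big\|(A-\zeta)^{-1}-\cJ(B-\zeta)^{-1}\cJ^*\big\|\le C\eps^\gamma\frac{\langle\zeta\rangle^3}{|\Im\zeta|^2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:iso}
\|\cJ\|\le C,\qquad\|\cJ^*\cJ-1\|_{H^1\to H^{-1}}\le C\eps^\gamma .
\end{equation}
\end{theorem}

To define densities of states, take smooth cutoffs $0\le\rho_N(X)\le1$, equal to $1$ on $[-N,N]^2$, supported in $[-N-1,N+1]^2$, and with derivatives bounded uniformly in $N$. On $L^2(\R^3)$, a function of $X$ acts through $X=\eps x$. On either space, set
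\[
\Trb[Y]=\lim_{N\to\infty}(2N)^{-2}\Tr(\rho_NY\rho_N).
\]
Area is thus measured in the moir\'e variable; the trace per unit area in $x$ is $\eps^2\Trb$. As the deformations are arbitrary, we take the limit along any fixed free ultrafilter on $\mathbb N$. This is the ordinary limit whenever the latter exists.

\begin{theorem}[Spectrum, dynamics and density of states]\label{th:cons}
Let $E_0,\delta>0$ and $f\in C_{\rm c}^\infty(\R;\R)$. Under Assumptions~\ref{as:V} and \ref{as:G}, there are $C,\eps_0>0$, depending also on $E_0,\delta,f$, such that the following holds for $\eps\le\eps_0$.
\begin{enumerate}
\item Every point of $\sigma(A)\cap[-E_0,E_0]$ is within $C\eps^\gamma$ of $\sigma(B)$, and every point of $\sigma(B)\cap[-E_0,E_0]$ is within $C\eps^\gamma$ of $\sigma(A)$.
\item For all $t\in\R$, $\;\|e^{-itA}f(A)-\cJ e^{-itB}f(B)\cJ^*\|\le C\eps^\gamma\langle t\rangle^3$.
\item The densities of states satisfy
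\begin{equation}\label{eq:dos}
\Big|\Trb\Big[f\Big(\frac{H-\ED}\eps\Big)\Big]-2\,\Trb[f(B^+)]\Big|\le C\eps^\gamma .
\end{equation}
\item If $-E_0\le E_1<E_2\le E_0$ and $\dist(E_i,\sigma(B))\ge\delta$ for $i=1,2$, then $E_1,E_2\notin\sigma(A)$ and, with no error term,
\[
\Trb\big[\mathbf 1_{[E_1,E_2]}(A)\big]=\Trb\big[\mathbf 1_{[E_1,E_2]}(B)\big].
\]
\end{enumerate}
\end{theorem}

The next result is a statement about $H$ alone. Let $\bM=\{\ell\in\R^2:2\ell^\perp\in\bL\}$ be the moir\'e lattice. The number of states per moir\'e cell in an interval $I$ is $|\R^2/\bM|\,\Trb[\mathbf 1_I(H)]$.

\begin{theorem}[A magic angle for the Schr\"odinger operator]\label{th:magic}
Let $V$ satisfy Assumption~\ref{as:V} with $\fa\ne0$, and let $\Vi=0$. There exist smooth $\bM$-periodic fields $u_\pm$, constants $\lambda_*,\delta>0$, and a continuous function $\mathfrak s:\R\to[0,\infty)$ vanishing only at $\pm\lambda_*$, with the following property. For every $\eta\in(0,\delta)$, there are smooth $\bM$-periodic fields $h_\pm$ and constants $\eta',\eps_0>0$ such that, for $\eps\le\eps_0$:
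\begin{enumerate}
\item If $\big||\lambda|-\lambda_*\big|\le\eta'$, then
\[
\sigma(H)\cap[\ED-\delta\eps,\ED+\delta\eps]\subset[\ED-\eta\eps,\ED+\eta\eps],
\]
and this band contains exactly four states per moir\'e cell.
\item If $|\lambda|\le1/\eta$, then every point of $[\ED-\mathfrak s(\lambda)\eps,\ED+\mathfrak s(\lambda)\eps]$ is within $\eta\eps$ of $\sigma(H)$.
\end{enumerate}
\end{theorem}

Since $\delta$ and $\mathfrak s$ do not depend on $\eta$, the band is as flat as we wish near the angle $\theta_*$ given by
\[
\sin\frac{\theta_*}2=\frac{2\kappa\fa^2}{\lambda_*}\,e^{-\kappa d},
\]
while the spectrum around $\ED$ spreads out when $\theta$ moves away from $\theta_*$. The constant $\lambda_*$ is given in \eqref{eq:lstar}. The four states are two per valley; spin is not counted.

\begin{proposition}[Examples]\label{pr:ex}
Let $V_0\in C_{\rm c}^\infty(\R^3)$ be radial and nonpositive, and suppose that $-\Delta+V_0$ has a negative eigenvalue. If the lattice constant $a_0$ is large enough, then
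$V(x,z)=\sum_{R\in\bL}\sum_\pm V_0(x-R\mp\tau,z)$
satisfies Assumption~\ref{as:V}, and $\fa\ne0$.
\end{proposition}

We add some comments on the scope of these results.
\begin{enumerate}
\item No arithmetic condition is imposed on $\theta$. The gaps and the exact count in Theorem~\ref{th:magic} hold at incommensurate angles, where $H$ has no Bloch decomposition.
\item The monolayer is fixed as $\theta\to0$, and the theorems do not require it to be in a strong binding regime. That regime is used only to produce examples.
\item The equality $w_{\rm AA}=w_{\rm AB}$ for rigid layers was found in \cite{CGG} for the formal effective model. In the present limit, it holds because each plane wave in the vacuum provides one tunnelling channel, so that each matrix in \eqref{eq:T} has rank one.
\item As in \cite{CM}, the potential is prescribed and not self-consistent. Our conditions on the decay of $V$ and on the size of $\Vi$ are stronger than those of \cite{CM}. The regime of fixed $d$ studied there corresponds to $|\alpha|\to\infty$ and is not covered.
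\item The deformation in Theorem~\ref{th:magic} untwists the layers around the AB and BA points and separates them elsewhere. It imitates lattice relaxation, but we do not claim that it minimizes an elastic energy. For rigid layers, Theorem~\ref{th:cons} reduces the question of flat bands to the BM Hamiltonian with $w_{\rm AA}=w_{\rm AB}$, which we do not analyse.
\end{enumerate}

\section{Analysis of the monolayer}\label{sec:mono}

\subsection{Matrix elements and vacuum tails}

\begin{lemma}\label{le:mat}
We have $v\ne0$. For $\xi\in\R^2$, real symmetric $e$, and bounded $W=W(z)$,
\begin{gather*}
2\langle\Phi_m,\xi\cdot D\Phi_n\rangle=v(\sigma\cdot\xi)_{mn},\qquad
-2\sum_{i,j}e_{ij}\langle\Phi_m,D_iD_j\Phi_n\rangle=S(e)_{mn},\\
\langle\Phi_m,D_i\partial_z\Phi_n\rangle=0,\qquad
\langle\Phi_m,W\Phi_n\rangle=\delta_{mn}\langle\Phi_1,W\Phi_1\rangle .
\end{gather*}
\end{lemma}

\begin{proof}
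The operators $D_\pm=D_1\pm iD_2$ multiply the rotation eigenvalue by $\omega^{\pm1}$, and functions with different rotation eigenvalues are orthogonal. Consider the five operators $D_\pm$, $D_\pm^2$ and $D_+D_-$. Only $D_+$ and $D_-^2$ can have a nonzero $(1,2)$ element, and only $D_+D_-$ can have nonzero diagonal elements. The two diagonal elements agree, by the reflection $x_2\mapsto-x_2$. With $\hat e=e_{11}-e_{22}+2ie_{12}$, we have
\begin{gather*}
2\xi\cdot D=(\xi_1-i\xi_2)D_++(\xi_1+i\xi_2)D_-,\\
\sum e_{ij}D_iD_j=\tfrac12(e_{11}+e_{22})D_+D_-+\tfrac14\big(\overline{\hat e}D_+^2+\hat eD_-^2\big).
\end{gather*}
This gives the first two identities, the constants being identified by taking $\xi=(1,0)$ and $e={\rm diag}(1,0)$. The third follows from parity in $z$, and the fourth from the rotation and the reflection. If $v$ were zero, degenerate perturbation theory would give eigenvalues $\ED+O(|\xi|^2)$ of $\HM(K+\xi)$, contradicting \eqref{eq:semi}.
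\end{proof}

\begin{lemma}\label{le:tail}
Let $\fa_{1,j}=\fa\,\overline\omega^j$ and $\fa_{2,j}=\fa\,\omega^j$. On $\R^3$,
\begin{gather}
|\Phi_m|+|\nabla\Phi_m|+|\nabla^2\Phi_m|\le Ce^{-\kappa|z|},\label{eq:decay}\\
\Big|\Phi_m(x,z)-\sum_{j=0}^2\fa_{m,j}\,e^{iK_j\cdot x-\kappa z}\Big|\le Ce^{-\kappa_1z}.\label{eq:tail}
\end{gather}
Moreover,
\begin{equation}\label{eq:overlap}
\fint_\Omega\int_\R\overline{\Phi_m}\,V\,e^{iK_j\cdot x-\kappa z}\,dz\,dx=-2\varsigma\kappa\,\overline{\fa_{m,j}} .
\end{equation}
\end{lemma}

\begin{proof}
Expand $\Phi_m=\sum_p\phi_p(z)e^{ip\cdot x}$ and $F:=-V\Phi_m=\sum_pF_p(z)e^{ip\cdot x}$, where $p\in K+\bL^*$. With $\kappa(p)=(|p|^2-\ED)^{1/2}\ge\kappa$, the eigenvalue equation gives
\begin{equation}\label{eq:conv}
\phi_p(z)=\frac1{2\kappa(p)}\int_\R e^{-\kappa(p)|z-z'|}F_p(z')\,dz'.
\end{equation}
As $\Phi_m\in H^1(\Omega\times\R)$, the norm $\|\Phi_m(\cdot,z)\|_{L^2(\Omega)}$ is bounded. Hence $\|F(\cdot,z)\|_{L^2(\Omega)}\le Ce^{-\beta|z|}$. Since $\beta>\kappa$, \eqref{eq:conv}, Parseval's identity and Minkowski's inequality give $\|\Phi_m(\cdot,z)\|_{L^2(\Omega)}\le Ce^{-\kappa|z|}$. Interior Schauder estimates yield \eqref{eq:decay}.

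By the same argument and \eqref{eq:gamma}, the sum of the modes with $|p|\ge2|K|$ is $O(e^{-\kappa_1|z|})$ in $L^2(\Omega)$. For the three remaining modes, \eqref{eq:a}, the reflection and the rotation give
\begin{equation}\label{eq:aj}
\frac1{2\kappa}\int_\R e^{\kappa z'}F_{K_j}(z')\,dz'=\fa_{m,j}.
\end{equation}
Therefore, for $z\ge-1$,
\[
\phi_{K_j}(z)-\fa_{m,j}e^{-\kappa z}=-\frac1\kappa\int_z^\infty\sinh\big(\kappa(z'-z)\big)F_{K_j}(z')\,dz'=O(e^{-\beta z}).
\]
The difference $\Phi^\flat$ in \eqref{eq:tail} is thus $O(e^{-\kappa_1z})$ in $L^2(\Omega)$ for $z\ge-1$. It solves $(-\Delta-\ED)\Phi^\flat=F$, so interior estimates give \eqref{eq:tail} for $z\ge0$. For $z\le0$, \eqref{eq:tail} follows from \eqref{eq:decay} and $e^{-\kappa z}\le e^{-\kappa_1z}$. Finally, \eqref{eq:overlap} is the complex conjugate of \eqref{eq:aj} after the substitution $z'=-z$.
\end{proof}

\subsection{Functions with energy close to the Dirac energy}

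Let $G=(-\Delta-\ED)^{-1}$ on $L^2(\R^3)$, and fix
\[
\mu=\min\big\{\beta-\kappa_1,\ \tfrac12|\ED|^{1/2}\big\}\in(0,\kappa).
\]
The kernel of $G$ is $e^{-|\ED|^{1/2}|r|}/(4\pi|r|)$. By Young's inequality and elliptic regularity, uniformly in $z_0\in\R$,
\begin{equation}\label{eq:G}
\sum_{j=0}^2\big\|e^{\mu|z-z_0|}\nabla^jGg\big\|\le C\big\|e^{\mu|z-z_0|}g\big\| .
\end{equation}

\begin{lemma}\label{le:one}
Let $f\in H^2(\R^3)$ and $g=(\HM-\ED)f$, and assume $e^{\mu|z|}g\in L^2$. Then
$f=\sum_{\nu,m}c^\nu_m(x)\Phi_m^\nu+r$, where
\[
\|c\|\le\|f\|,\qquad\|\nabla c\|+\|e^{\mu|z|}r\|\le C\|e^{\mu|z|}g\| .
\]
\end{lemma}

\begin{proof}
Fix $k_0>0$ so small that the discs of radius $k_0$ around the points of $\{K,-K\}+\bL^*$ are disjoint. Suppose that the Fourier transform $\widehat c$ is supported in $\{|\xi|\le k_0\}$. The Bloch component of $\sum c^\nu_m\Phi^\nu_m$ at $k=\nu K+\xi$ is then a fixed multiple of $e^{i\xi\cdot x}\sum_m\widehat c^{\,\nu}_m(\xi)\Phi^\nu_m$, and the components outside the discs vanish. By Parseval's identity, $c\mapsto\sum c^\nu_m\Phi^\nu_m$ is an isometry on such functions. Choose $c$ so that its image is the orthogonal projection of $f$ onto the range. Then $\|c\|\le\|f\|$.

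Let $f_k,g_k,r_k$ denote Bloch components. Outside the discs, \eqref{eq:semi} gives $\|r_k\|=\|f_k\|\le C\|g_k\|$. For $k=\nu K+\xi$ in a disc, it gives $|\xi|\|f_k\|\le C\|g_k\|$. The function $\widetilde f=e^{-i\xi\cdot x}f_k\in L^2_{\nu K}$ satisfies $\|\widetilde f\|_{H^1}\le C(\|f_k\|+\|g_k\|)$, and hence
\[
\|(\HM(\nu K)-\ED)\widetilde f\|\le\|g_k\|+\|(2\xi\cdot D+|\xi|^2)\widetilde f\|\le C\|g_k\| .
\]
The eigenvalue $\ED$ of $\HM(\nu K)$ is isolated, since the essential spectrum is nonnegative. As $e^{-i\xi\cdot x}r_k$ is the part of $\widetilde f$ orthogonal to the eigenspace, $\|r_k\|\le C\|g_k\|$. Integrating in $k$ gives $\|\nabla c\|+\|r\|\le C\|g\|$.

To insert the weight, write
\[
(-\Delta-\ED)r=g-Vr+\sum_{\nu,m}\big(2\nabla c^\nu_m\cdot\nabla_x\Phi^\nu_m+\Delta c^\nu_m\,\Phi^\nu_m\big).
\]
We conclude by \eqref{eq:G}, \eqref{eq:decay} and $\|\Delta c\|\le k_0\|\nabla c\|$.
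\end{proof}

\section{Two-scale estimates for the bilayer}\label{sec:two}

From now on, $\eps$ is small, so that $d$ is large and $\Psi_s$ is a diffeomorphism of $\R^3$ whose differential is $1+O(\eps)$. Set $H_s=-\Delta+V_s$. The chain rule gives, for $f=f(y,t)$,
\begin{equation}\label{eq:chain}
\begin{split}
H_s(f\circ\Psi_s)={}&\Big(\HM f-2\eps\sum_{i,j}e^s_{ij}D_iD_jf+2\eps\nabla h_s\cdot\nabla_y\partial_tf\Big)\circ\Psi_s\\
&+O(\eps^2)\big(|\nabla f|+|\nabla^2f|\big)\circ\Psi_s ,
\end{split}
\end{equation}
where $e^s$ and $\nabla h_s$ are evaluated at $X=\eps x$. By \eqref{eq:b} and \eqref{eq:regime}, for fixed $0<a<a'$ and uniformly in $x$,
\begin{equation}\label{eq:int}
\int_\R e^{-a|t_s|-a'|t_{-s}|}\,dz\le Ce^{-ad},\qquad
\int_\R e^{-\kappa|t_+|-\kappa|t_-|}\,dz\le Cde^{-\kappa d}\le C\eps^\gamma,
\end{equation}
and $\eps^{-1}e^{-\kappa_1d}\le C\eps^\gamma$.

\subsection{The Hamiltonian on modulated Bloch functions}

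\begin{lemma}\label{le:av}
Let $g\in L^\infty(\R^2)$ be $3\bL$-periodic with mean value $\langle g\rangle$, and let $F\in W^{1,1}(\R^2)$. Then
\[
\Big|\int_{\R^2}\big(g(y_s(X/\eps))-\langle g\rangle\big)F(X)\,dX\Big|\le C\eps\|g\|_\infty\|F\|_{W^{1,1}}.
\]
\end{lemma}

\begin{proof}
Change variables to $Y=\eps y_s(X/\eps)=\cR_{s\theta/2}X-\eps u_s(X)$. Replacing the Jacobian by $1$ costs $C\eps\|g\|_\infty\|F\|_{L^1}$. On each cell of $3\eps\bL$, the function $g(Y/\eps)-\langle g\rangle$ has mean zero, so we may subtract from $F$ its mean over that cell. The $L^1$ Poincar\'e inequality on each cell concludes the proof.
\end{proof}

By \eqref{eq:arith}, the lemma applies to $g=\overline{g'}g''$ when $g'$ and $g''$ have quasimomenta $\nu'K$ and $\nu K$, and then $\langle g\rangle=0$ if $\nu\ne\nu'$. This is what decouples the valleys.

\begin{proposition}\label{pr:cons}
The bounds \eqref{eq:iso} hold. For $c\in H^2(\R^2;\C^8)$ and $c'\in H^1(\R^2;\C^8)$, we have $\cJ c\in H^2(\R^3)$ and
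\begin{gather}
\|A\cJ c\|\le C\big(\|c\|_{H^1}+\eps\|c\|_{H^2}\big),\label{eq:AJ}\\
\big|\langle\cJ c',A\cJ c\rangle-\langle c',Bc\rangle\big|\le C\|c'\|_{H^1}\big(\eps^\gamma\|c\|_{H^1}+\eps\|c\|_{H^2}\big).\label{eq:gal}
\end{gather}
\end{proposition}

\begin{proof}
The boundedness of $\cJ$ and the fact that $\cJ c\in H^2$ follow from \eqref{eq:decay}. In each inner product below, we use $\eps^2dx=dX$ and, for fixed $x$, $dz=dt_s$.

Lemma~\ref{le:av}, with $g=\int\overline{\Phi^{\nu'}_m}\Phi^\nu_n\,dt$ and $F$ a product of components of $\overline{c'}$ and $c$, gives
\[
\langle\cJ_sc_s',\cJ_sc_s\rangle=\langle c'_s,c_s\rangle+O(\eps)\|c'\|_{H^1}\|c\|_{H^1}.
\]
By \eqref{eq:int}, $|\langle\cJ_{-s}c'_{-s},\cJ_sc_s\rangle|\le C\eps^\gamma\|c'\|\|c\|$. This proves \eqref{eq:iso}. Next, write
\[
A\cJ_sc_s=\eps^{-1}(H_s+\Vi-\ED)\cJ_sc_s+\eps^{-1}V_{-s}\cJ_sc_s=:Y_s+Z_s .
\]

\noindent{\bf Step 1: the intralayer term.} By \eqref{eq:chain}, \eqref{eq:decay} and the Leibniz rule,
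\begin{align*}
\eps^{-1}Y_s={}&\sum_{\nu,n}\Big[2Dc^\nu_{s,n}\cdot D\Phi^\nu_n+c^\nu_{s,n}\Big(-2\sum_{i,j}e^s_{ij}D_iD_j+2\nabla h_s\cdot\nabla_y\partial_t+\eps^{-1}\Vi(z)\Big)\Phi^\nu_n\Big]\\
&+O(\eps)\big(|c|+|\nabla c|+|\nabla^2c|\big)e^{-\kappa|t_s|}.
\end{align*}
Here $c$ and its derivatives are evaluated at $X$, the Bloch functions and their derivatives at $(y_s,t_s)$, and $z=t_s+sd/2+h_s(X)$. It follows that $Y_s$ satisfies the bound in \eqref{eq:AJ}. By the second inequality in \eqref{eq:int}, $\langle\cJ_{-s}c'_{-s},Y_s\rangle$ is bounded by the right-hand side of \eqref{eq:gal}.

In $\langle\cJ_sc'_s,Y_s\rangle$, we apply Lemma~\ref{le:av} to each term in brackets at fixed $t_s=t$, and then integrate in $t$. The periodic factors are $O(e^{-2\kappa|t|})$, and the slow factors have $W^{1,1}$ norm at most $C\|c'\|_{H^1}\|c\|_{H^2}$. The mean values are given by Lemma~\ref{le:mat} for $\nu=\nu'=+$, by complex conjugation for $\nu=\nu'=-$, and vanish otherwise. We obtain the diagonal block of $B$ in the layer $s$, with an error $O(\eps)\|c'\|_{H^1}\|c\|_{H^2}$.

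\medskip
\noindent{\bf Step 2: the interlayer term.} We have $|Z_s|\le C|c(X)|e^{-\beta|t_{-s}|-\kappa|t_s|}$. Since $\kappa<\kappa_1<\min\{\beta,2\kappa\}$, \eqref{eq:int} gives
\begin{gather*}
\|Z_s\|\le C\eps^{-1}e^{-\kappa d}\|c\|\le C\|c\|,\\
|\langle\cJ_sc'_s,Z_s\rangle|\le C\eps^{-1}e^{-\kappa_1d}\|c'\|\|c\|\le C\eps^\gamma\|c'\|\|c\| .
\end{gather*}
This proves \eqref{eq:AJ}. It remains to compute $\langle\cJ_{-s}c'_{-s},Z_s\rangle$.

Take $s=-$. By \eqref{eq:tail} and \eqref{eq:b},
\begin{equation}\label{eq:subst}
\Phi_n(y_-,t_-)=e^{-\kappa(d+h)}\sum_j\fa_{n,j}\,e^{-iK_j\cdot b}\,e^{iK_j\cdot y_+-\kappa t_+}+O\big(e^{-\kappa_1(d+t_+)}\big),
\end{equation}
and the conjugate formula holds for $\Phi^-_n$. In the inner product, this is multiplied by $\eps^{-1}\big(\overline{\Phi^{\nu'}_m}V\big)(y_+,t_+)$. As $\kappa_1<\beta$, the remainder contributes $O(\eps^{-1}e^{-\kappa_1d})\|c'\|\|c\|$. In the main term, the only fast variable is $y_+$, and the factor $e^{-\kappa h-iK_j\cdot b}$ is bounded and Lipschitz in $X$. Lemma~\ref{le:av} applies, with an error $O(\eps)\|c'\|_{H^1}\|c\|_{H^1}$. The mean values between different valleys vanish. For $\nu=\nu'=+$, \eqref{eq:overlap} shows that the coefficient of $\overline{c'^{\,+}_{+,m}}\,c^+_{-,n}$ is
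\[
-2\varsigma\kappa\,\eps^{-1}e^{-\kappa(d+h)}\sum_j\overline{\fa_{m,j}}\,\fa_{n,j}\,e^{-iK_j\cdot b}=\lambda e^{-\kappa h}\,T(b)_{mn}.
\]
For $\nu=\nu'=-$ we get the complex conjugate.

For $s=+$, we use \eqref{eq:tail} and \eqref{eq:overlap} with $z$ replaced by $-z$, together with $y_+=y_-+b$ and $t_+=t_--d-h$. The two extra factors $\varsigma$ cancel, and $e^{-iK_j\cdot b}$ becomes $e^{iK_j\cdot b}$. The constant matrices in \eqref{eq:T} being Hermitian, the result is $\lambda e^{-\kappa h}T(b)^*$. This proves \eqref{eq:gal}.
\end{proof}

\subsection{All low-energy states are modulated Bloch functions}

\begin{proposition}\label{pr:comp}
Let $\psi\in H^2(\R^3)$ and $\|\psi\|_A=\|\psi\|+\|A\psi\|$. There is $c\in H^1(\R^2;\C^8)$ such that
\[
\|c\|_{H^1}\le C\|\psi\|_A,\qquad\|\psi-\cJ c\|\le C\eps\|\psi\|_A .
\]
\end{proposition}

\begin{proof}
Let $F=(H-\Vi-\ED)\psi$, so that $\|F\|\le C\eps\|\psi\|_A$. Define the layer components $\psi_s=-GV_s\psi$. Then
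\begin{equation}\label{eq:fad}
\psi=\psi_++\psi_-+GF,\qquad(H_s-\ED)\psi_s=-V_s(\psi_{-s}+GF).
\end{equation}
Since $h_s$ is bounded, \eqref{eq:G} gives
\begin{equation}\label{eq:psis}
\sum_{j=0}^2\|e^{\mu|t_s|}\nabla^j\psi_s\|\le C\|\psi\| .
\end{equation}
We need to control the size of each component on the other layer, namely the finite quantity
\[
\mathfrak m=\sum_{s=\pm}\big\|e^{-\kappa_1|t_{-s}|}\psi_s\big\| .
\]

Put $f_s=\psi_s\circ\Psi_s^{-1}$. As $\beta-\mu\ge\kappa_1$, we infer from \eqref{eq:chain}, \eqref{eq:fad} and \eqref{eq:psis} that
\[
\|e^{\mu|t|}(\HM-\ED)f_s\|\le C\big(\mathfrak m+\eps\|\psi\|_A\big).
\]
Apply Lemma~\ref{le:one} to $f_s$, call the resulting amplitude $\widetilde c_s$, and set $c_s(X)=\eps^{-1}\widetilde c_s(y_s(X/\eps))$. Then $\psi_s=\cJ_sc_s+r_s$, with
\begin{equation}\label{eq:cr}
\|c_s\|\le C\|\psi\|,\qquad\eps\|\nabla c_s\|+\|e^{\mu|t_s|}r_s\|\le C\big(\mathfrak m+\eps\|\psi\|_A\big).
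\end{equation}

We insert this decomposition into the definition of $\mathfrak m$. The first part decays at the full rate $\kappa$: by \eqref{eq:decay} and \eqref{eq:int},
\[
\|e^{-\kappa_1|t_{-s}|}\cJ_sc_s\|\le Ce^{-\kappa d}\|c_s\|\le C\eps\|\psi\| .
\]
For the remainder, $|t_+|+|t_-|\ge d-C$ gives $e^{-\kappa_1|t_{-s}|}\le Ce^{-\mu d}e^{\mu|t_s|}$. Hence
\[
\mathfrak m\le C\eps\|\psi\|+Ce^{-\mu d}\big(\mathfrak m+\eps\|\psi\|_A\big).
\]
For small $\eps$, we have $Ce^{-\mu d}\le\frac12$, and therefore $\mathfrak m\le C\eps\|\psi\|_A$. The result follows from \eqref{eq:cr} and $\psi-\cJ c=r_++r_-+GF$.
\end{proof}

\section{Proofs of Theorems~\ref{th:res} and \ref{th:cons}}\label{sec:proof}

\subsection{The resolvent}

We have already proved \eqref{eq:iso}. Let $Z=\langle\zeta\rangle/|\Im\zeta|\ge1$. The operator $B$ is a constant-coefficient elliptic Dirac operator plus a potential that is uniformly bounded and Lipschitz. Thus $\|(B+i)^jc\|$ is uniformly equivalent to $\|c\|_{H^j}$ for $j=1,2$, and
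\begin{equation}\label{eq:ell}
\|(B-\zeta)^{-1}\|_{L^2\to H^1}+\|(B-\zeta)^{-1}\|_{H^1\to H^2}\le CZ .
\end{equation}

Let $f\in L^2(\R^3)$ with $\|f\|=1$, and let $\psi=(A-\zeta)^{-1}f$. Then $\|\psi\|_A\le CZ$, and Proposition~\ref{pr:comp} gives
\[
\psi=\cJ c'+r,\qquad\|c'\|_{H^1}\le CZ,\qquad\|r\|\le C\eps Z .
\]
Set
\[
g=c'-(B-\zeta)^{-1}\cJ^*f,\qquad c=(B-\overline\zeta)^{-1}g .
\]
By \eqref{eq:ell}, $\|g\|_{H^1}\le CZ$, $\|c\|_{H^1}\le CZ\|g\|$ and $\|c\|_{H^2}\le CZ^2$. Now
\begin{align*}
\|g\|^2&=\langle c',(B-\overline\zeta)c\rangle-\langle f,\cJ c\rangle\\
&=\langle c',(B-\overline\zeta)c\rangle-\langle\cJ c',(A-\overline\zeta)\cJ c\rangle-\langle r,(A-\overline\zeta)\cJ c\rangle .
\end{align*}
Proposition~\ref{pr:cons} yields
\[
\|g\|^2\le C\langle\zeta\rangle Z\big(\eps^\gamma\|c\|_{H^1}+\eps\|c\|_{H^2}\big)\le C\langle\zeta\rangle\big(\eps^\gamma Z^2\|g\|+\eps Z^3\big).
\]
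As $\gamma\le\frac12$, we get $\|g\|\le C\eps^\gamma\langle\zeta\rangle Z^2$. Since $\psi-\cJ(B-\zeta)^{-1}\cJ^*f=\cJ g+r$, this proves Theorem~\ref{th:res}.\qed

\subsection{Spectrum and dynamics}

Write $R_A=(A-i)^{-1}$ and $R_B=(B-i)^{-1}$. By duality, $R_B:H^{-1}\to L^2$ is uniformly bounded. So \eqref{eq:iso} gives
\begin{equation}\label{eq:RJJ}
\|R_B(\cJ^*\cJ-1)c\|\le C\eps^\gamma\|c\|_{H^1}.
\end{equation}
Also, for each bounded interval $I$,
\begin{equation}\label{eq:isoI}
\|\cJ c\|=(1+O(\eps^\gamma))\|c\|\qquad\text{for }c\in\operatorname{Ran}\mathbf 1_I(B).
\end{equation}

Let $|E|\le E_0$. If $E\in\sigma(B)$, take a unit vector $c$ in the spectral subspace of $B$ for $[E-\eps,E+\eps]$. By \eqref{eq:res} and \eqref{eq:RJJ},
\[
R_A\cJ c=\cJ R_Bc+O(\eps^\gamma)=(E-i)^{-1}\cJ c+O(\eps^\gamma).
\]
As $\|\cJ c\|\ge\frac12$, the spectral theorem gives $\dist(E,\sigma(A))\le C\eps^\gamma$.

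If $E\in\sigma(A)$, take a unit vector $\psi$ with $\|(A-E)\psi\|\le\eps$, and set $c=(E-i)R_B\cJ^*\psi$. Then $\|c\|_{H^1}\le C$, and \eqref{eq:res} gives $\psi=\cJ c+O(\eps^\gamma)$. In particular, $\|c\|\ge1/C$. Inserting this expression for $\psi$ into the definition of $c$ and using \eqref{eq:RJJ}, we get $c=(E-i)R_Bc+O(\eps^\gamma)$. Hence $\dist(E,\sigma(B))\le C\eps^\gamma$, and assertion 1 is proved.

A smooth function $f$ supported in a fixed bounded interval has a compactly supported extension $\widetilde f$ to $\C$ with $|\dbar\widetilde f(\zeta)|\le C\|f\|_{C^3}|\Im\zeta|^2$. The Helffer--Sj\"ostrand formula $f(A)=\frac1\pi\int_\C\dbar\widetilde f(\zeta)(A-\zeta)^{-1}dL(\zeta)$, see \cite{DS}, and \eqref{eq:res} give
\begin{equation}\label{eq:fc}
\|\mathcal E_f\|\le C\eps^\gamma\|f\|_{C^3},\qquad\mathcal E_f:=f(A)-\cJ f(B)\cJ^* .
\end{equation}
Applying this to $E\mapsto e^{-itE}f(E)$ proves assertion 2.

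\subsection{Density of states}

An operator norm bound does not by itself control the density of states, because a moir\'e cell contains of order $\eps^{-2}$ atoms. We will combine it with an absorption argument.

Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. Consider bounded operators $Y$ between the spaces $L^2(\R^3)$ and $L^2(\R^2;\C^8)$, or from one of them to itself. Call $Y$ \emph{almost local} if $\|Y\rho_N-\rho_NY\|_2=O(N^{1/2})$ as $N\to\infty$, all other parameters being fixed. This class is stable under sums, products and adjoints. It contains $\cJ$, since $\cJ\rho_N=\rho_N\cJ$. If $Y$ is self-adjoint and almost local, so is $f(Y)$ for real $f\in C_{\rm c}^\infty(\R)$. This follows from Fourier inversion and the Duhamel bound $\|[e^{itY},\rho_N]\|_2\le|t|\,\|[Y,\rho_N]\|_2$.

For almost local $Y$, set $\tn Y=\lim_N(2N)^{-1}\|Y\rho_N\|_2\in[0,\infty]$, along the chosen ultrafilter. This quantity is subadditive. Since $\|Y^*\rho_N\|_2=\|\rho_NY\|_2$, we have, for almost local operators,
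\begin{equation}\label{eq:ideal}
\tn{Y^*}=\tn Y,\qquad\tn{Y_1YY_2}\le\|Y_1\|\,\tn Y\,\|Y_2\| .
\end{equation}

\begin{lemma}\label{le:HS}
Let $f\in C_{\rm c}^\infty(\R;\R)$, and let $\eps$ be small, depending on the support of $f$. Then $f(A)$ and $f(B)$ are almost local, $\tn{f(A)}<\infty$, and $\tn{f(B)}\le C_f$ uniformly in the parameters.
\end{lemma}

\begin{proof}
Let $I=[-E',E']$ contain the support of $f$, with $\eps E'\le|\ED|/2$. Put $P=\mathbf 1_I(A)$ and $U=V_++V_-+\Vi$. Then $P=-GUP+GP(\eps AP)$ and $\|G\|\,\|\eps AP\|\le\frac12$. By iteration,
\[
P=-\sum_{n\ge0}G^{n+1}UP(\eps AP)^n .
\]
The convolution kernel of $G^{n+1}$ has norm at most $C|\ED|^{-n}$ in $L^2(\R^3)$, and $\sup_x|U(x,\cdot)|\in L^2(\R)$. Computing Hilbert--Schmidt norms from the kernels, we get, for $\vartheta\in C_{\rm c}(\R^2_X)$,
\[
\|\vartheta P\|_2\le C'\|\vartheta\|_{L^2}.
\]
Here $C'$ may depend on all the parameters, but not on $\vartheta$. In particular, $\tn{f(A)}<\infty$.

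For smooth real $\vartheta$, integration by parts gives
\[
\|\vartheta\nabla\psi\|^2\le C\big(\|\vartheta H\psi\|^2+\|\vartheta\psi\|^2+\||\nabla\vartheta|\psi\|^2\big).
\]
Summing over an orthonormal basis of $\operatorname{Ran}P$ yields $\|\vartheta\nabla P\|_2\le C'\|\vartheta\|_{H^1}$. The commutator $[A,\rho_N]$ is a first-order operator with bounded coefficients, supported in a frame of area $O(N)$. Hence $\|[A,\rho_N]P\|_2=O(N^{1/2})$. Since $P$ commutes with $e^{itA}$, Duhamel's formula gives $\|[f(A),\rho_N]P\|_2=O(N^{1/2})$. The remaining part $[f(A),\rho_N](1-P)=P[f(A),\rho_N](1-P)$ obeys the same bound, by taking adjoints.

For $B$, the operator $(1-\Delta)\mathbf 1_I(B)$ is uniformly bounded, so $\|\vartheta\mathbf 1_I(B)\|_2\le C\|\vartheta\|_{L^2}$ with a uniform constant. As $[B,\rho_N]$ is a bounded function supported in the frame, the same argument applies.
\end{proof}

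We now prove assertion 3. Choose a real $g\in C_{\rm c}^\infty(\R)$ equal to $1$ on the support of $f$. Then
\[
\mathcal E_f=\mathcal E_g\,f(A)+\cJ g(B)\cJ^*\,\mathcal E_f+\cJ\big[g(B)(\cJ^*\cJ-1)g(B)\big]f(B)\cJ^* .
\]
The operators $\mathcal E_f$, $\mathcal E_g$ and the one in brackets have norm $O(\eps^\gamma)$. By \eqref{eq:ideal} and Lemma~\ref{le:HS},
\[
\tn{\mathcal E_f}\le C\eps^\gamma\big(\tn{f(A)}+1\big)\le C\eps^\gamma\big(\tn{\mathcal E_f}+1\big).
\]
Since $\tn{\mathcal E_f}$ is finite, it follows that $\tn{\mathcal E_f}\le C\eps^\gamma$. Using \eqref{eq:isoI}, taking the adjoint, and using \eqref{eq:isoI} again,
\[
\tn{\cJ f(B)\cJ^*}=(1+O(\eps^\gamma))\tn{\cJ f(B)}=(1+O(\eps^\gamma))\tn{f(B)} .
\]
Hence $\tn{f(A)}^2=\tn{f(B)}^2+O(\eps^\gamma)$, that is, $\Trb[f^2(A)]=\Trb[f^2(B)]+O(\eps^\gamma)$. This holds for every real test function. Writing $4f=(f+g)^2-(f-g)^2$ and using $\Trb[f(B^-)]=\Trb[f(B^+)]$, we obtain \eqref{eq:dos}.

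For assertion 4, assertion 1 shows that $E_1$ and $E_2$ are at distance at least $\delta/2$ from $\sigma(A)$. The projections $P_A=\mathbf 1_{[E_1,E_2]}(A)$ and $P_B=\mathbf 1_{[E_1,E_2]}(B)$ are therefore equal to $f(A)$ and $f(B)$ for a single test function $f$, whose support and $C^3$ norm are controlled by $E_0$ and $\delta$. Let $Y=P_A\cJ P_B$. By \eqref{eq:fc} and \eqref{eq:iso},
\[
YY^*=P_A+O(\eps^\gamma),\qquad Y^*Y=P_B+O(\eps^\gamma).
\]
Take a real $f_1\in C_{\rm c}^\infty(0,\infty)$ with $f_1(t)=t^{-1/2}$ on $[\frac12,2]$. For small $\eps$, the almost local operator $W=Yf_1(Y^*Y)$ satisfies $W^*W=P_B$ and $WW^*=P_A$. Consequently,
\[
\Trb[P_A]=\tn{W^*}^2=\tn W^2=\Trb[P_B].
\]
This completes the proof of Theorem~\ref{th:cons}.\qed

\section{Proof of Theorem~\ref{th:magic}}\label{sec:magic}

We choose the deformation so that $B^+$ is close to a chiral operator whose zero modes can be found exactly. As in \cite{TKV,BEWZ}, the flat band comes from multiplying by a meromorphic function whose pole is cancelled by a zero.

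\subsection{The deformation}

After a dilation of $\R^3$, we may assume $a_0=2\sqrt3$. We identify $X$ with $X_1+iX_2$, and write $\partial,\dbar$ for the complex derivatives. The lattice $\bM$ is generated by $\frac12(\pm3+i\sqrt3)$, and $2X^\perp=\pm\tau$ at $X=\pm1$. The points of $\pm1+\bM$ are at mutual distance at least $1$. For $\ell\in\bM$,
\[
T(b+2\ell^\perp)=\chi(\ell)T(b),\qquad\chi(\ell):=e^{-2iK\cdot\ell^\perp}=\exp\Big(\frac{4\pi i}{3\sqrt3}\Im\ell\Big).
\]
In particular, $3$ and $\omega-1$ belong to $\bM$, and
\begin{equation}\label{eq:chi}
\chi(3)=1,\qquad\chi(\omega-1)=\omega,\qquad\chi(\omega\ell)=\chi(\ell),\qquad\chi(\overline\ell)=\overline{\chi(\ell)} .
\end{equation}
By \eqref{eq:arith},
\[
T(\tau)=\begin{pmatrix}0&0\\3&0\end{pmatrix},\qquad T(-\tau)=\begin{pmatrix}0&3\\0&0\end{pmatrix}.
\]

Fix $0<r_0<r_1<\frac12$. Let $\Xi_0$ be real, smooth and radial, supported in $\{|X|<\frac12\}$, and equal to $|X|^2$ for $|X|\le r_1$. Let $F\ge0$ be smooth and radial, supported in $\{|X|\le r_0\}$, with $\int F=1$. For a parameter $\eta'>0$, define
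\begin{gather*}
\Xi=\sum_{\ell\in\bM}\sum_\pm\Xi_0(\,\cdot\mp1-\ell),\qquad F_{\rm per}=\sum_{\ell\in\bM}\sum_\pm F(\,\cdot\mp1-\ell),\\
u_\pm=\pm\tfrac12(\nabla\Xi)^\perp,\qquad h_\pm=\mp\frac1{2\kappa}\log(F_{\rm per}+\eta').
\end{gather*}
Then $e^{-\kappa h}=F_{\rm per}+\eta'$. On the disc of radius $r_1$ around $\pm1+\ell$, the stacking is constant: $b=\pm\tau+2\ell^\perp$.

Let $B_0(\lambda)$ be the operator \eqref{eq:B} with $e^{-\kappa h}$ replaced by $F_{\rm per}$. It does not depend on $\eta'$, and
\begin{equation}\label{eq:BB0}
\|B^+-B_0(\lambda)\|\le6|\lambda|\eta' .
\end{equation}
The fields $u_s$ are divergence free, and $e^s_{11}-e^s_{22}-2ie^s_{12}=-2is\,\partial^2\Xi$. Ordering the components by sublattice, we find
\[
B_0(\lambda)=\begin{pmatrix}0&\cD^*\\ \cD&0\end{pmatrix},\qquad
\cD=\begin{pmatrix}-2i(v\dbar+g_1\partial^2\Xi)&3\lambda F_+\\3\lambda F_-&-2i(v\dbar-g_1\partial^2\Xi)\end{pmatrix},
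\]
where $F_+=\sum_\ell\chi(\ell)F(\,\cdot-1-\ell)$ and $F_-=\sum_\ell\overline{\chi(\ell)}F(\,\cdot+1-\ell)$.

The Bloch fibres of $B^+$, $B_0(\lambda)$ and $\cD$ are indexed by the unitary characters $\xi$ of $\bM$. In the fibre $\xi$, the upper layer has multiplier $\chi\xi$ and the lower layer has multiplier $\xi$. Here, a function $p$ has multiplier $\xi$ if $p(X+\ell)=\xi(\ell)p(X)$ for $\ell\in\bM$. We denote the fibres of $\cD$ by $\cD_\xi$.

\subsection{The zero modes}

Let $\varphi$ be the $\bM$-periodic solution with mean zero of $v\dbar\varphi=g_1\partial^2\Xi$. The function $\Xi$ is real and satisfies $\Xi(-X)=\Xi(\overline X)=\Xi(X)$. By uniqueness, $\varphi(-X)=-\varphi(X)$ and $\overline{\varphi(\overline X)}=\varphi(X)$. Thus $\varphi(1)=-\varphi(-1)$ is real. Since $\partial^2|X|^2=0$, $\varphi$ is holomorphic in the discs of radius $r_1$ around $\pm1$. Set
\[
q=\frac{3\lambda}{2\pi iv}\,e^{2\varphi(1)} .
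\]

\begin{lemma}\label{le:mero}
The space $\ker\cD_\xi$ is isomorphic to the space of pairs $(P_1,P_2)$ of meromorphic functions with multipliers $\chi\xi$ and $\xi$, whose only possible poles are simple poles on $1+\bM$ and $-1+\bM$ respectively, and which satisfy
\begin{equation}\label{eq:resid}
\operatorname{Res}_1P_1=qP_2(1),\qquad\operatorname{Res}_{-1}P_2=qP_1(-1).
\end{equation}
\end{lemma}

\begin{proof}
Write an element of the kernel as $(e^{-\varphi}p_1,e^\varphi p_2)$. It is smooth by ellipticity, and the equations become
\begin{equation}\label{eq:p}
\dbar p_1=\frac{3\lambda}{2iv}F_+e^{2\varphi}p_2,\qquad\dbar p_2=\frac{3\lambda}{2iv}F_-e^{-2\varphi}p_1 .
\end{equation}
So $p_1$ is holomorphic outside the closed discs of radius $r_0$ around $1+\bM$, and $p_2$ outside those around $-1+\bM$. In particular, $n=e^{2\varphi}p_2$ is holomorphic for $|X-1|<r_1$. The Cauchy transform
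\[
\mathcal C(X)=\frac{3\lambda}{2\pi iv}\int_{\R^2}\frac{F(Y-1)\,n(Y)}{X-Y}\,dY
\]
solves the first equation of \eqref{eq:p} in that disc. As $F$ is radial, the mean value property gives $\mathcal C(X)=qp_2(1)/(X-1)$ for $|X-1|>r_0$. Hence the restriction of $p_1$ to the exterior of its discs has a meromorphic continuation $P_1$, given for $|X-1|<r_1$ by
\begin{equation}\label{eq:P1}
P_1=p_1-\mathcal C+\frac{qp_2(1)}{X-1}.
\end{equation}
The function $P_2$ is obtained in the same way, with the same $q$ because $e^{-2\varphi(-1)}=e^{2\varphi(1)}$. Since $P_2=p_2$ near $1$ and $P_1=p_1$ near $-1$, \eqref{eq:resid} holds.

Conversely, given $(P_1,P_2)$, define $p_1$ in the disc around $1$ by \eqref{eq:P1}, with $P_2$ in place of $p_2$. Extend it to the translated discs using the multiplier, and set $p_1=P_1$ elsewhere. Define $p_2$ likewise. This gives a smooth solution of \eqref{eq:p}, and the two constructions are inverse to each other.
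\end{proof}

We recall some classical facts on elliptic functions. An entire function with a unitary multiplier $\xi\ne1$ vanishes, and an elliptic function with at most one simple pole per cell is constant. By the Riemann--Roch theorem, for $\xi\ne1$ there is a unique meromorphic function $\cG_\xi$ with multiplier $\xi$, with simple poles on $\bM$ and no others, and with residue $1$ at $0$. It has exactly one zero modulo $\bM$, counted with multiplicity. By uniqueness, $\cG_{\overline\xi}(X)=-\cG_\xi(-X)$.

Let $\cG=\cG_\chi$. Uniqueness and \eqref{eq:chi} give $\cG(\omega X)=\overline\omega\,\cG(X)$ and $\overline{\cG(\overline X)}=\cG(X)$. Then
\[
\overline\omega\,\cG(1)=\cG(\omega)=\chi(\omega-1)\cG(1)=\omega\,\cG(1).
\]
So the zeros of $\cG$ are the points of $1+\bM$, and they are simple. On $(0,1)$, the function $\cG$ is real, has no zero or pole, and is positive near $0$. Therefore $\cG'(1)<0$. We define
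\begin{equation}\label{eq:lstar}
\lambda_*=\frac{2\pi|v|}3\,e^{-2\varphi(1)}\,|\cG'(1)|^{-1/2},
\end{equation}
so that $q^2\cG'(1)=\lambda^2/\lambda_*^2$.

\begin{lemma}\label{le:ker}
If $|\lambda|=\lambda_*$, then $\dim\ker\cD_\xi=1$ for all $\xi$. Otherwise, the dimension is $1$ for $\xi\in\{1,\overline\chi\}$ and $0$ for all other $\xi$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{le:mero} and the identity $\cG(X-3)=\cG(X)$, which gives $\cG(-2)=0$ and $\cG'(-2)=\cG'(1)$.

If $\xi=1$, then $P_2$ is a constant, and the first condition in \eqref{eq:resid} forces $P_1=qP_2\,\cG(X-1)$. The second condition holds since $\cG(-2)=0$. If $\xi=\overline\chi$, then $P_1$ is a constant, and the second condition forces $P_2=qP_1\,\cG_{\overline\chi}(X+1)$. The first holds since $\cG_{\overline\chi}(2)=-\cG(-2)=0$. In both cases the dimension is $1$.

Let $\xi\notin\{1,\overline\chi\}$. Then $P_2=a\,\cG_\xi(X+1)$ for some $a\in\C$, and the first condition determines $P_1$ uniquely. We claim that
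\[
P_1=aq\,\cG(X-1)\,\cG_\xi(X+1).
\]
Indeed, this function has multiplier $\chi\xi$ and the required residue at $1$, and the pole of the last factor at $-1$ is cancelled by the zero of $\cG(X-1)$. Its value at $-1$ is $aq\,\cG'(1)$. The second condition thus reads $a=aq^2\cG'(1)$, independently of $\xi$.
\end{proof}

\subsection{End of the proof}

The operator $\cD_\xi$ is a lower-order perturbation of $-2iv\dbar$ on a sum of flat line bundles over a torus, so it has index zero. The kernel of the fibre of $B_0(\lambda)$ therefore has dimension $2\dim\ker\cD_\xi$. The fibres have compact resolvents, and their eigenvalues depend continuously on $(\xi,\lambda)$.

For $|\lambda|=\lambda_*$, the kernel has dimension $2$ for every $\xi$. By compactness of the set of characters, there is $\delta>0$ with
\[
\sigma(B_0(\pm\lambda_*))\cap(-3\delta,3\delta)=\{0\}.
\]
For general $\lambda$, let $\mathfrak s(\lambda)$ be the maximum over $\xi$ of the smallest singular value of $\cD_\xi$. This function is continuous, and by Lemma~\ref{le:ker} it vanishes exactly at $\pm\lambda_*$. The smallest singular value is $0$ at $\xi=1$, so $[-\mathfrak s(\lambda),\mathfrak s(\lambda)]\subset\sigma(B_0(\lambda))$.

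Let $0<\eta<\delta$. By \eqref{eq:BB0}, we can choose $\eta'$ so small that
\begin{align*}
\|B^+-B_0(\lambda)\|&\le\eta/2&&\text{if }|\lambda|\le1/\eta,\\
\|B^+-B_0(\pm\lambda_*)\|&\le\eta/2&&\text{if }|\lambda\mp\lambda_*|\le\eta' .
\end{align*}
This fixes $h_\pm$. In both cases $\lambda$ is bounded. Since $\fa\ne0$, Assumption~\ref{as:G} holds with a fixed $M$, and Theorem~\ref{th:cons} applies. Recall that $\sigma(B)=\sigma(B^+)$.

In the first case, Theorem~\ref{th:cons}(1) gives assertion 2 for small $\eps$. In the second case,
\[
\sigma(B)\cap[-2\delta,2\delta]\subset[-\eta/2,\eta/2],
\]
and Theorem~\ref{th:cons}(1) gives the inclusion in assertion 1. By continuity along the segment from $B_0(\pm\lambda_*)$ to $B^+$, each fibre of $B^+$ has exactly two eigenvalues in $[-\delta,\delta]$. Hence $\Trb[\mathbf 1_{[-\delta,\delta]}(B)]=4/|\R^2/\bM|$. The points $\pm\delta$ are at distance at least $\delta/2$ from $\sigma(B)$, so Theorem~\ref{th:cons}(4) gives the same value for $A$. As this value does not depend on the ultrafilter, it is an ordinary limit.\qed

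\section{Proof of Proposition~\ref{pr:ex}}\label{sec:ex}

The symmetry and decay conditions are clear. For the others we use a Birman--Schwinger reduction; the analogous strong binding analysis in two dimensions is due to Fefferman, Lee-Thorp and Weinstein \cite{FLW}. The symbol $o(\cdot)$ refers to $a_0\to\infty$. We identify $m\in\R^2$ with $(m,0)\in\R^3$, and in this section we drop the factor $|\Omega|^{-1}$ from the inner product of $L^2_k$.

Let $Q=|V_0|^{1/2}$, and let $e_0<0$ be the ground state energy of $-\Delta+V_0$. For $E<0$ and $m\in\R^2$, let $\cK_m(E)$ be the operator on $L^2(\R^3)$ with kernel
\[
Q(r)\,\frac{e^{-|E|^{1/2}|r-r'+m|}}{4\pi|r-r'+m|}\,Q(r').
\]
The largest eigenvalue $\Lambda(E)$ of the compact operator $\cK_0(E)$ is simple, with a normalized radial eigenfunction $\phi_E\ge0$. It is continuous and strictly increasing in $E$, and $\Lambda(e_0)=1$. We restrict $E$ to a small compact interval around $e_0$, on which $1-\cK_0(E)$ is uniformly invertible on $\phi_E^\perp$. For large $|m|$, both $\|\cK_m(E)\|$ and $\langle\phi_E,\cK_m(E)\phi_E\rangle$ are comparable to $e^{-|E|^{1/2}|m|}/|m|$. The latter matrix element depends only on $|m|$. Let $\mathfrak t=\mathfrak t(E)>0$ be its value at the nearest-neighbour distance $|m|=|\tau|$.

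Define $\mathcal Qf=(Qf(\cdot+\tau),Qf(\cdot-\tau))$ for $f\in L^2_k$, so that $V=-\mathcal Q^*\mathcal Q$. With $G_k=(-\Delta-E)^{-1}$ on $L^2_k$, the operator $\cK(k,E)=\mathcal QG_k\mathcal Q^*$ has the blocks
\[
\cK(k,E)_{ss'}=\sum_{R\in\bL}e^{ik\cdot R}\,\cK_{(s-s')\tau-R}(E),\qquad s,s'=\pm1 .
\]
The map $\mathcal Q$ is a bijection from $\ker(\HM(k)-E)$ onto $\ker(1-\cK(k,E))$. When these spaces are trivial,
\begin{equation}\label{eq:BS}
(\HM(k)-E)^{-1}=G_k+G_k\mathcal Q^*(1-\cK(k,E))^{-1}\mathcal QG_k .
\end{equation}

For large $a_0$, take the Schur complement of $\cK(k,E)-1$ on the span of $(\phi_E,0)$ and $(0,\phi_E)$. It is an $\bL^*$-periodic Hermitian matrix
\[
\mathcal M(k,E)=\Lambda(E)-1+\mathfrak t\begin{pmatrix}0&\Gamma(k)\\ \overline{\Gamma(k)}&0\end{pmatrix}+\mathcal M'(k,E),\qquad
\Gamma(k)=e^{2ik\cdot\tau}\sum_{j=0}^2e^{ik\cdot\cR^j\tau}.
\]
The remainder $\mathcal M'$ consists of terms with $|m|\ge\sqrt3|\tau|$ and of terms at least quadratic in the $\cK_m$ with $m\ne0$. Therefore, uniformly in $k$ and $E$,
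\begin{equation}\label{eq:rem}
|\mathcal M'|+a_0^{-1}|\nabla_k\mathcal M'|=o(\mathfrak t).
\end{equation}

The symmetry $f\mapsto\overline{f(-x,z)}$ gives $\mathcal M_{11}=\mathcal M_{22}$, and complex conjugation gives $\mathcal M(-k,E)=\overline{\mathcal M(k,E)}$. At $k=K$, the rotation acts on the two basis vectors by ${\rm diag}(\overline\omega,\omega)$, by \eqref{eq:arith}. Hence $\mathcal M(K,E)$ is a scalar, equal to $\Lambda(E)-1+o(1)$. It vanishes at some $\ED=e_0+o(1)$. This proves the Dirac point condition.

Let $\varrho(k)=\dist(k,\{K,-K\}+\bL^*)$. The function $\Gamma$ is the usual nearest-neighbour symbol of graphene, and $|\Gamma(k)|\ge c\,a_0\varrho(k)$ with a universal $c>0$. As $\mathcal M(\pm K,\ED)=0$, \eqref{eq:rem} gives, at $E=\ED$,
\[
|\mathcal M_{11}|\le o(\mathfrak t)\,a_0\varrho(k),\qquad|\mathcal M_{12}|\ge(c-o(1))\,\mathfrak t\,a_0\varrho(k).
\]
The eigenvalues of $\mathcal M$ are $\mathcal M_{11}\pm|\mathcal M_{12}|$. So, for fixed large $a_0$, $\|\mathcal M(k,\ED)^{-1}\|\le C/\varrho(k)$. The Schur formula and \eqref{eq:BS} give $\|(\HM(k)-\ED)^{-1}\|\le C/\varrho(k)$, which is \eqref{eq:semi}.

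Finally, $\mathcal Q\Phi_1$ is a nonzero multiple of $(\phi_{e_0},0)+o(1)$. As $a_0\to\infty$, we have $K\to0$ and $\kappa\to|e_0|^{1/2}$. By \eqref{eq:a}, $\fa$ is a nonzero multiple of
\[
\int_{\R^3}e^{|e_0|^{1/2}z}\,Q\,\phi_{e_0}+o(1),
\]
and this integral is positive.\qed

\end{document}
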